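\documentclass[10pt,oneside]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{introthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\g}{\mathfrak g}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fS}{\mathfrak S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\sL}{\mathsf L}
\newcommand{\dd}{\mathrm d}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Def}{\mathrm{Def}}
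\newcommand{\Op}{\mathrm{Op}}
\newcommand{\Inv}{\mathrm{Inv}}
\newcommand{\rel}{\mathrm{rel}}
\newcommand{\BV}{\mathrm{BV}}
\newcommand{\Spin}{\mathrm{Spin}}

\title{Quantizing Maximal Super Yang--Mills Theory through Its Twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that maximally supersymmetric Yang--Mills theory on $\RR^n$, for $n\le 7$ and any semisimple gauge algebra, has a perturbative BV quantization preserving all sixteen supercharges at every loop order. Its quantum observables therefore form a factorization algebra with a homotopy action of the supertranslation algebra. The essential cases are the non-renormalizable ones, $n=5,6,7$. We show that supersymmetry anomalies are detected by the family of classical twists, and then exclude them using the orbits of square-zero supercharges. We also show that for $n=5,6$ every invariant supersymmetric counterterm of dimension greater than ten is a full superspace integral.
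\end{abstract}

\section{Introduction}

Twisting takes a supersymmetric field theory and a supercharge of square zero, and returns a much simpler theory which is topological or holomorphic in each direction of spacetime. Elliott and Safronov \cite{ES} made this construction precise for observables, modelled as factorization algebras in the sense of Costello and Gwilliam \cite{CG}, and classified the available supercharges in dimensions up to ten. Their construction starts from a factorization algebra on which a supersymmetry algebra acts. For classical super Yang--Mills theories such an action exists up to coherent homotopy, and the twists were computed by Elliott, Safronov and Williams \cite{ESW}. For the quantum theories it exists only if supersymmetry survives renormalization.

With sixteen supercharges this is a real difficulty. The supersymmetry algebra closes only on shell, and no regularization is known to preserve it to all orders. One has to break supersymmetry and then try to restore it with counterterms, one loop order at a time. The obstruction at each order is a cohomology class of local functionals, the \emph{supersymmetry anomaly}. For $n\le 4$ power counting leaves finitely many candidates. For $n\geq 5$ the theory is not renormalizable, and the candidates involve local operators of arbitrarily large dimension.

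In this paper we use the classical twists to quantize the untwisted theory. In outline, the results are the following.
\begin{itemize}
\item Supersymmetry anomalies are detected by the twists, taken together as a family over the variety of square-zero supercharges.
\item In dimensions at most seven this family has no room for an anomaly, so the quantum theory exists with all of its supersymmetry.
\item In dimensions five and six the family has no cohomology at all in high scaling dimension. This forces counterterms to be full superspace integrals.
\end{itemize}

\begin{remark}
Quantization is perturbative throughout: we construct formal power series in $\hbar$, in the framework of Costello \cite{Cos}. For $n\geq5$ the result is an effective field theory, with new free parameters at higher loop orders. Supersymmetry acts in the $L_\infty$ sense, as it already does classically.
\end{remark}

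\subsection{Supersymmetric quantization}

Fix a complex semisimple Lie algebra $\g$ with a nondegenerate invariant symmetric form. By \emph{maximal super Yang--Mills theory} on $\RR^n$ we mean the dimensional reduction of ten-dimensional super Yang--Mills theory with gauge algebra $\g$. A \emph{supersymmetric quantization} is a Lorentz and R-symmetry invariant solution of the quantum master equation which is equivariant for the whole supertranslation algebra (Definition \ref{def:quant}).

\begin{introthm}[See Theorem \ref{thm:quantization}]\label{intro1}
For $1\le n\le 7$, maximal super Yang--Mills theory on $\RR^n$ has a supersymmetric quantization to all orders in $\hbar$.
\end{introthm}

It follows that all twists in these dimensions are obtained from a single quantum factorization algebra (Corollary \ref{cor:fact}). Some bound on $n$ is needed, because the ten-dimensional theory has the hexagon gauge anomaly. We make no claim for $n=8,9$.

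Theorem \ref{intro1} comes from a cohomological statement. Let $\Def_\Delta$ be the complex of invariant local functionals of scaling dimension $\Delta$ with coefficients in the supersymmetry ghosts. The $\ell$-loop anomaly lies in $H^1(\Def_\Delta)$ for $\Delta=(n-4)(\ell-1)$. The group $H^0(\Def_\Delta)$ classifies supersymmetric counterterms whose Lagrangian has dimension $n+\Delta$.

\begin{introthm}[See Theorem \ref{thm:vanishing}]\label{intro2}
We have $H^1(\Def_\Delta)=0$ if $n\le4$ and $\Delta\le0$, and also if $5\le n\le7$ and $\Delta\geq0$. If $n=5$ or $6$ and $n+\Delta>10$, then every class in $H^0(\Def_\Delta)$ is a D-term: on shell it has the form $\int Q_1\cdots Q_{16}\,\mathsf O$ for a gauge-invariant local operator $\mathsf O$.
\end{introthm}

In dimension four the absence of anomalies is known from algebraic renormalization, see White \cite{White} and Baulieu, Bossard and Sorella \cite{BBS}. We include $n\le4$ because it takes little extra work. Bossard, Howe and Stelle \cite{BHS} extended the algebraic method to higher dimensions in order to constrain logarithmic divergences. We know of no earlier proof that the anomalies vanish to all orders in any dimension $n\geq5$. Wang and Williams \cite{WW} quantize holomorphic-topological theories with at least two topological directions, which covers many individual twists but not the untwisted theory. The D-term statement agrees with the known short invariants $F^4$ and $\partial^2F^4$, of dimensions $8$ and $10$, which were found for unitary gauge groups in \cite{DHHK,BHLSW}.

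\subsection{Anomalies and twists}

Let $\PP$ be the projective space of supercharges. In Section \ref{sec:local} we construct a complex of vector bundles $\cF^{\rel}$ on $\PP$, depending on $\Delta$. It is acyclic away from the square-zero supercharges, and at such a supercharge $Q$ it is built from the gauge-invariant local operators of the $Q$-twist.

\begin{introthm}[See Corollary \ref{cor:detect}]\label{intro3}
For $n\geq3$ and $\Delta\geq0$, the anomaly group $H^1(\Def_\Delta)$ is a quotient of the hypercohomology group $\HH^{n+1}(\PP,\cF^{\rel})^\chi$. Here $\chi$ denotes the part on which the Lorentz and R-symmetries act by the orientation character.
\end{introthm}

We estimate this group one orbit of supercharges at a time. On each orbit of pure spinors, invariance under two one-parameter subgroups of the stabilizer gives two linear equations for the quantum numbers of a class. There are two ways to assemble the orbits, exchanged by Serre duality, and they give different equations. For $n\le7$ these equations leave almost no solutions in the degree of an anomaly, and the few that remain can be handled directly.

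The idea of spreading the deformation complex over a projective space of spinors, and of reading off D-terms from a connecting homomorphism, is due to Movshev and Schwarz \cite{MS}. It was developed in all dimensions by Chang, Lin, Wang and Yin \cite{CLWY}. These works study classical single-trace deformations, defined for all the groups $\mathrm U(N)$ at once. To exclude anomalies we must control one cohomological degree higher, for arbitrary products of traces and at finite rank. The estimates along orbits do this. They use local cohomology and weights in the manner of Kempf \cite{Kempf} and Teleman \cite{Teleman}.

\subsection{Structure of the paper}

Section \ref{sec:quant} recalls the classical theory and reduces quantization to cohomology. All of the analysis is there, and it is quoted from \cite{Cos}. Section \ref{sec:local} moves the problem to $\PP$, computes the twisted local operators, and derives the linear equations attached to each orbit. Section \ref{sec:dims} examines these equations dimension by dimension and proves the main theorems.

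\section{Supersymmetric Quantization and Its Obstructions}\label{sec:quant}

\subsection{The Classical Theory}

We work over $\CC$. Fix an orthogonal decomposition $V_{10}=V\oplus U$ of the vector representation of $\Spin(10)$, with $V=\RR^n\otimes\CC$. Let $\Sigma$ be a semi-spin representation, of dimension $16$, with its pairing $\Gamma\colon\Sym^2\Sigma\to V_{10}$. Write $\rho$ for Clifford multiplication. The supertranslation algebra is $T=V\oplus\Pi\Sigma$, with bracket the $V$-component of $\Gamma$. Its Chevalley--Eilenberg algebra is
\[C^\bullet(T)=\CC[\lambda]\otimes\Lambda[\xi],\qquad \dd_T\xi=v_V.\]
Here $\lambda$ and $\xi$ are coordinates on $\Sigma$ and $V$, both of degree $1$, we put $v=\Gamma(\lambda,\lambda)$, and $v_V$ is the component of $v$ in $V$.

Let $G\subset\Spin(10,\CC)$ be the preimage of $\mathrm S(\mathrm O(V)\times\mathrm O(U))$. It contains the Lorentz and R-symmetry groups, together with a parity transformation. Let $\chi$ be the character $\det_V$ of $G$. A superscript $\chi$ denotes the $\chi$-isotypic part.

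The fields are $\g$-valued: a ghost $c$, a field $A$ with values in $V_{10}^*$ (the connection and the scalars), a spinor $\psi$, and their antifields. As coordinate functions they have the following ghost numbers and dimensions.
\[
\begin{array}{c|cccccc}
 & c&A&\psi&\psi^+&A^+&c^+\\\hline
\mathrm{gh}&1&0&0&-1&-1&-2\\
\text{dimension}&0&1&3/2&5/2&3&4
\end{array}
\]
We give $\partial_\mu$, $\lambda$, $\xi$ and $\int\dd^nx$ the dimensions $1$, $-1/2$, $-1$ and $-n$.

\begin{theorem}[{\cite{BBOW}, \cite{ESW}}]\label{thm:classical}
For $n=10$ there is a $\Spin(10)$-invariant local functional $\fS=S_{\BV}+S_1+S_2+\xi^\mu H_\mu$ satisfying $\dd_T\fS+\frac12\{\fS,\fS\}=0$, of the following form.
\begin{itemize}
\item $S_{\BV}$ is the BV action of super Yang--Mills theory, and $H_\mu$ generates the translation $\partial_\mu$.
\item $S_1$ is a linear combination of $\int(A^+,\Gamma(\lambda,\psi))$ and $\int(\psi^+,\rho(F_A)\lambda)$.
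\item $S_2$ is a nonzero multiple of $\int(c^+,\iota_vA)$ plus a term without derivatives which is quadratic in $\lambda$ and in $\psi^+$.
\end{itemize}
\end{theorem}

Setting the derivatives along $U$ to zero gives a $G$-invariant solution $\fS$ on $\RR^n$, of dimension $4-n$. Put $\delta=\{S_{\BV}+S_1+S_2,-\}$, and let $\delta_{\BV}$ be its value at $\lambda=0$. Then $\delta$ preserves dimension, and the master equation says that
\begin{equation}\label{eq:square}
\delta^2=-\partial_{v_V}.
\end{equation}
Up to normalization, $\delta c=-\frac12[c,c]+\iota_vA$.

\begin{definition}
For an integer $\Delta$, let $\Def_\Delta$ be the complex of local functionals with coefficients in $\CC[\lambda]$, modulo field-independent terms, which have dimension $\Delta$ and are invariant under translations, $G$ and constant gauge transformations. Its differential is $\delta$.
\end{definition}

\subsection{Effective Field Theories}

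Costello's construction needs a gauge-fixing operator. To obtain one we add a decoupled field $\eta\in\Omega^0\otimes\g$ and its antifield, both of dimension $2$. We add to $\fS$ the term $\frac12\int(\eta,\eta)$, the translation generator of the new fields, and the multiple of $\int(\eta^+,\partial_{v_V}\eta^+)$ which restores the master equation. The new fields form a contractible pair, so they do not change the cohomology of $\Def_\Delta$.

Use the metric to identify antifields with forms. On the connection and the fields attached to it, the linear BV differential $\dd_{\mathrm{lin}}$ and the gauge-fixing operator $\dd^{\mathrm{GF}}$ are
\begin{align*}
\dd_{\mathrm{lin}}&\colon\ c\mapsto(\dd c,0),&&(A,\eta)\mapsto(\dd^*\dd A,\eta),&&(A^+,\eta^+)\mapsto\dd^*A^+,\\
\dd^{\mathrm{GF}}&\colon\ c^+\mapsto(\dd c^+,-c^+),&&(A^+,\eta^+)\mapsto(Y,\dd^*Y),&&(A,\eta)\mapsto\dd^*A-\eta,
\end{align*}
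where $Y=A^++\dd\eta^+$. On the antifields of the scalars and of the spinor, $\dd^{\mathrm{GF}}$ is the identity and the Dirac operator respectively, up to sign. One checks directly that $\dd^{\mathrm{GF}}$ is self-adjoint, that it squares to zero, and that $[\dd_{\mathrm{lin}},\dd^{\mathrm{GF}}]$ is the Laplacian $\Box$. Write $\Pi_L=\dd^{\mathrm{GF}}\int_0^Le^{-\tau\Box}\dd\tau$ for the propagator. Write $\BV_L$ and $\{-,-\}_L$ for the BV Laplacian and bracket at scale $L$.

A \emph{pre-theory} is a family $\{I[L]\}_{L>0}$ of translation-invariant effective interactions, modulo field-independent terms, satisfying the renormalization group equation and the locality axiom of \cite{Cos}. We take coefficients in the completion of $C^\bullet(T)$, and we require the classical limit to be $\fS$. Terms of $\fS$ which contain $\lambda$ or $\xi$ are treated as interactions. The \emph{quantum master equation} is the vanishing of
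\[\Theta[L]=(\dd_{\mathrm{lin}}+\dd_T+\hbar\,\BV_L)I[L]+\tfrac12\{I[L],I[L]\}_L.\]
We use the following results from \cite[Chapters 2, 4 and 5]{Cos}.
\begin{enumerate}
\item[(C1)] Pre-theories are obtained from local actions by adding local counterterms and summing Feynman graphs. A pre-theory modulo $\hbar^\ell$ extends to one modulo $\hbar^{\ell+1}$, and the extensions form a torsor for local functionals of degree $0$.
\item[(C2)] Suppose $\Theta=0$ modulo $\hbar^\ell$. For any extension, the coefficient of $\hbar^\ell$ in $\Theta[L]$ has a limit $\Theta_\ell$ as $L\to0$. It is a local functional of degree $1$, closed for $\dd_T+\{\fS,-\}$, and it vanishes exactly when $\Theta=0$ modulo $\hbar^{\ell+1}$. Changing the extension by $I'$ changes $\Theta_\ell$ by $\dd_TI'+\{\fS,I'\}$.
\item[(C3)] Rescaling $\RR^n$ by $\tau>0$ acts on pre-theories. Each Taylor coefficient of a rescaled pre-theory depends on $\tau$ as a finite sum of terms $\tau^i(\log\tau)^j$.
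\end{enumerate}
In (C3) we rescale every variable according to its dimension, and give $\hbar$ dimension $4-n$. This fixes the classical theory and preserves the quantum master equation. We call a pre-theory \emph{homogeneous} if only $i=0$ occurs.

The translation action should receive no quantum corrections. Since $(\dd^{\mathrm{GF}})^2=0$ we have $\Pi_L\partial_\mu\Pi_{L'}=0$, and since the $\xi^\mu$ anticommute we have $(\xi\cdot\partial)\Pi_L(\xi\cdot\partial)=0$. So in a nontrivial Feynman graph the vertex $\xi^\mu H_\mu$ can occur only on an external leg, and at most once on each. Hence it needs no counterterms, and a pre-theory $I^\circ$ with coefficients in $\CC[[\lambda]]$ determines the pre-theory
\begin{equation}\label{eq:xi}
I[L](\Phi)=\xi^\mu H_\mu(\Phi)+I^\circ[L]\big(\Phi+\Pi_L\,\xi^\mu\partial_\mu\Phi\big),
\end{equation}
with signs as dictated by the Feynman rules.

\begin{definition}\label{def:quant}
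A \emph{supersymmetric quantization} is a homogeneous pre-theory of the form \eqref{eq:xi} which satisfies the quantum master equation and is invariant under the compact forms of $G$ and of the group of constant gauge transformations.
\end{definition}

\begin{prop}\label{prop:obstruction}
If $H^1(\Def_{(n-4)(\ell-1)})=0$, then every supersymmetric quantization modulo $\hbar^\ell$ extends to one modulo $\hbar^{\ell+1}$.
\end{prop}

\begin{proof}
Extend $I^\circ$ using (C1), and average over the compact symmetry group. At order $\hbar^\ell$ the renormalization group equation is linear in the new term, with a source built from the old terms, which are homogeneous. So by (C3) we may replace the new term by its component with $i=0$. Locality is preserved, because up to any given polynomial degree this component is a finite linear combination of rescalings. Define $I$ by \eqref{eq:xi}. Then $\Theta_\ell$ is invariant, and $\hbar^\ell\Theta_\ell$ rescales, relative to $\fS$, by a polynomial in $\log\tau$. Rescaling acts diagonally on local functionals, so $\Theta_\ell$ has dimension $(n-4)(\ell-1)$.

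We claim that $\Theta_\ell$ does not depend on $\xi$. Let $Y_\mu$ be the linear vector field of the operator $\Pi_L\partial_\mu$. The functional $Y_\mu H_\nu$ is antisymmetric in $\mu,\nu$ by the symmetry of the propagator, and symmetric by integration by parts, so it is zero. Thus \eqref{eq:xi} gives
\[(\partial/\partial\xi^\mu-Y_\mu)I[L]=H_\mu.\]
Apply the derivation $\partial/\partial\xi^\mu-Y_\mu$ to $\Theta[L]$. It anticommutes with $\dd_T$. It also anticommutes with $\BV_L$, since the kernel of $\Pi_L\partial_\mu e^{-L\Box}$ is antisymmetric. What remains, up to a constant and an overall sign, is $I[L]$ acted on by the sum of $[\dd_{\mathrm{lin}},Y_\mu]$ and $\{H_\mu,-\}_L$. These are the vector fields of $(1-e^{-L\Box})\partial_\mu$ and $e^{-L\Box}\partial_\mu$. Their sum is a translation, which kills $I[L]$. Hence $(\partial/\partial\xi^\mu-Y_\mu)\Theta[L]=0$, and letting $L\to0$ proves the claim.

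On translation-invariant functionals which do not depend on $\xi$, the differential $\dd_T+\{\fS,-\}$ is $\delta$. So $\Theta_\ell$ defines a class in $H^1(\Def_{(n-4)(\ell-1)})$. By hypothesis $\Theta_\ell=-\delta I'$ with $I'$ invariant, independent of $\xi$ and of the same dimension. Changing $I^\circ$ by $\hbar^\ell I'$ gives the required extension.
\end{proof}

From now on we omit $\eta$.

\subsection{Gauge-Invariant Local Operators}

Let $\sL_0$ be the span of the components of $c,A,\psi,\psi^+,A^+,c^+$, without their gauge indices. Let $\sL=\sL_0\otimes\Sym(V)$ be the span of their derivatives at the origin. Let $\sL^{\rel}\subset\sL$ be spanned by all of these except the undifferentiated ghost. The local operators and the \emph{relative} local operators are
\[\Op=\big(\Sym^{>0}(\sL\otimes\g^*)\big)^\g,\qquad\Op^{\rel}=\big(\Sym^{>0}(\sL^{\rel}\otimes\g^*)\big)^\g.\]
On $\sL^{\rel}\otimes\g^*$ the undifferentiated ghost enters $\delta$ only through a constant gauge transformation. Hence $\delta$ preserves $\Op^{\rel}$. By \eqref{eq:square} the operator $\dd_T+\xi^\mu\partial_\mu+\delta$ squares to zero, and we get complexes
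\[C_\Delta=\big(C^\bullet(T)\otimes\Op\big)^\chi_\Delta,\qquad C^{\rel}_\Delta=\big(C^\bullet(T)\otimes\Op^{\rel}\big)^\chi_\Delta,\]
where the subscript selects dimension $\Delta$. They are bounded below and finite-dimensional in each degree. In particular the filtrations we put on them are finite in each degree.

\begin{lemma}\label{lem:descent}
There is a quasi-isomorphism $C_\Delta[n]\to\Def_\Delta$.
\end{lemma}

\begin{proof}
Take the coefficient of $\xi^1\cdots\xi^n$ and integrate it. This is a chain map, and it accounts for the character $\chi$. Translation-invariant local functionals are the coinvariants $\Op_V$, and $\Op$ is a free $\Sym(V)$-module. So the Koszul complex $\Lambda[\xi]\otimes\Op$ resolves $\Op_V[-n]$. Filtering by the degree in $\lambda$ gives the result.
\end{proof}

The next lemma is a form of the vanishing of low-degree characteristic cohomology, see \cite{BBH}.

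\begin{lemma}\label{lem:relative}
Let $n\geq3$ and $\Delta\geq0$. Then $H^i(C^{\rel}_\Delta)\to H^i(C_\Delta)$ is surjective for $i\le n+1$.
\end{lemma}

\begin{proof}
We first show that $H^i(\Def_\Delta)=0$ for $i\le-2$. Filter by the degree in $\lambda$ and the polynomial degree $k$ in the fields. There are no $\g$-invariants for $k=1$. So it suffices to show that $(\sL^{\otimes k})_V$, with the linear BV differential, is exact in degrees $\le-2$ for $k\geq2$.

The complex $\sL$ is the sum of the Maxwell, Klein--Gordon and Dirac complexes of free $\Sym(V)$-modules, and it lies in degrees $-2,\dots,1$. It is exact in negative degrees. Indeed, the Klein--Gordon and Dirac symbols are injective, and a polynomial solution of $p^2x=p\,(p\cdot x)$ is a polynomial multiple of $p$. So $H^0(\sL)$ embeds in a module of projective dimension at most $2<n$, and some translation acts injectively on it. That translation then acts injectively on all positive tensor powers of $H^0(\sL)$.

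Now $(\sL^{\otimes k})_V=\sL_0\otimes\sL^{\otimes(k-1)}$. Take cohomology of the second factor first. In degrees $\le-2$ this leaves only $c^+\otimes H^0(\sL)^{\otimes(k-1)}$. The next differential is $c^+\otimes x\mapsto\pm A^{+\mu}\otimes\partial_\mu x$, which is injective. By Lemma \ref{lem:descent} we conclude that $H^i(C_\Delta)=0$ for $i\le n-2$.

For $\Delta\geq0$ we have $C^\bullet(T)^\chi_\Delta=0$, so adjoining the unit to $\Op$ or $\Op^{\rel}$ changes neither complex. Filter by the total degree of all variables other than the undifferentiated ghost. This gives the Hochschild--Serre spectral sequence
\[E_2^{p,r}=H^p(C^{\rel}_\Delta)\otimes H^r(\g)\ \Longrightarrow\ H^{p+r}(C_\Delta).\]
The lowest nonzero group $H^p(C^{\rel}_\Delta)$ survives, so $H^p(C_\Delta^{\rel})=0$ for $p\le n-2$. Since $H^1(\g)=H^2(\g)=0$, only the row $r=0$ contributes in total degrees $\le n+1$.
\end{proof}

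\section{Localization to the Square-Zero Supercharges}\label{sec:local}

\subsection{A Complex of Vector Bundles}

Let $\PP=\PP(\Sigma)\cong\PP^{15}$. In the dimension $\Delta$ part of $C^\bullet(T)\otimes\Op$, replace the polynomials of degree $j$ in $\lambda$ by the line bundle $\cO(j)$, allowing all integers $j$. We obtain a $G$-equivariant complex of vector bundles $\cF$ on $\PP$, with $\Gamma(\PP,\cF)^\chi=C_\Delta$. In the same way $\Op^{\rel}$ gives $\cF^{\rel}$.

Here is a convenient description. An operator of ghost number $\mathrm{gh}$ and dimension $D$ defines a copy of $\cO(2D)$, which we place in degree $\mathrm{gh}+2D$. This turns $\sL_0$, $\sL$, $\sL^{\rel}$, $\Op$ and $\Op^{\rel}$ into graded vector bundles $\cL_0$, $\cL$, $\cL^{\rel}$, $\cA$ and $\cA^{\rel}$. They lie in positive degrees and have finite rank in each degree. The operator $\delta$ is $\cO$-linear of degree $1$ on $\cA$, and its linear part acts on $\cL$. Then
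\[\cF=\bigoplus_{j=0}^n\Lambda^j\big(V^*(-2)\big)[j]\otimes\cA(-2\Delta)[2\Delta],\]
and similarly for $\cF^{\rel}$.

Let $Z\subset\PP$ be the zero scheme of $v_V$, the projective variety of square-zero supercharges. For $Q\in Z$ the fibre $(\cA_Q,\delta)$ is the complex of local operators of the $Q$-twist. Filtering by the degree in $\cA$ leaves the Koszul complex of $v_V$. So $\cF$ is acyclic away from $Z$, and
\begin{equation}\label{eq:koszul}
\cF\simeq\cA|_Z(-2\Delta)[2\Delta]\quad\text{on any open set where $v_V$ vanishes transversally.}
\end{equation}
The same holds for $\cF^{\rel}$.

\begin{prop}\label{prop:tate}
\begin{enumerate}
\item If $\Delta<8-n$, then $H^i(C_\Delta)\cong\HH^i(\PP,\cF)^\chi$ for all $i$.
\item For all $\Delta$ and all $i>n$ we have $H^i(C^{\rel}_\Delta)\cong\HH^i(\PP,\cF^{\rel})^\chi$.
\item If $n\geq3$, every class in the kernel of $H^n(C^{\rel}_\Delta)\to\HH^n(\PP,\cF^{\rel})^\chi$ is a D-term. That is, the $\lambda$-independent part of the associated local functional agrees on shell with $\int Q_1\cdots Q_{16}\,\mathsf O$, where the $Q_i$ are a basis of $\Sigma$ and $\mathsf O$ is gauge-invariant.
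\end{enumerate}
\end{prop}

\begin{proof}
Line bundles on $\PP$ have cohomology only in degrees $0$ and $15$. Let $\cD$ be the complex obtained by applying $H^{15}(\PP,-)^\chi$ to the terms of $\cF$. There is a long exact sequence
\[\cdots\to H^{i-16}(\cD)\to H^i(C_\Delta)\to\HH^i(\PP,\cF)^\chi\to H^{i-15}(\cD)\to\cdots,\]
and likewise in the relative case. Only the line bundles $\cO(j)$ with $j\le-16$ contribute to $\cD$. All those occurring in $\cF$ have $j\geq-2n-2\Delta$, and this proves (1).

Every differentiated ghost is exact in $\sL^{\rel}$. So $\sL^{\rel}$, and hence $(\Op^{\rel},\delta_{\BV})$, has no cohomology in positive ghost number. Filter $\cD^{\rel}$ so that only $\delta_{\BV}$ remains. The degree of a class is its ghost number, plus its degree in $\xi$, plus $j$. This is at most $n-16$, which proves (2).

For (3), the proof of Lemma \ref{lem:relative} shows that $(\Op^{\rel},\delta_{\BV})$ has cohomology only in ghost number $0$. This cohomology is the $T$-module $\Inv$ of gauge-invariant local operators on shell. The truncation $\tau_{\le0}\Op^{\rel}$ is preserved by $\delta$, so we may replace $\Op^{\rel}$ by $\Inv$. Then $H^{n-16}(\cD^{\rel})$ is spanned by the classes of $\xi^1\cdots\xi^n\,(\lambda^1\cdots\lambda^{16})^{-1}\,\mathsf O$ with $\mathsf O\in\Inv$.

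The connecting map is natural in the $T$-module, and is defined before taking $\chi$-parts. So it suffices to compute it for $\mathsf O=1$ in the enveloping algebra of $T$. In that case the complex on $\PP$ is acyclic, so the connecting map is an isomorphism onto the Lie algebra cohomology in degree $n$. This group is spanned by a class with leading term $\xi^1\cdots\xi^n\,Q_1\cdots Q_{16}$.
\end{proof}

Combining this with Lemmas \ref{lem:descent} and \ref{lem:relative} gives the following.

\begin{corollary}\label{cor:detect}
Let $n\geq3$ and $\Delta\geq0$. Then $H^1(\Def_\Delta)$ is a quotient of $\HH^{n+1}(\PP,\cF^{\rel})^\chi$. If $\HH^n(\PP,\cF^{\rel})^\chi=0$, then every class in $H^0(\Def_\Delta)$ is a D-term.
\end{corollary}

\subsection{Twisted Local Operators}

We recall the geometry of spinors in dimension ten, see \cite{Igusa} and \cite{ES}. The zero scheme $X\subset\PP$ of $v$ is the smooth ten-dimensional variety of pure spinors. The map $Q\mapsto K=\Gamma(Q,\Sigma)$ identifies it with one component of the Grassmannian of maximal isotropic subspaces of $V_{10}$. The derivative of $v$ identifies its normal bundle $N$ with $K(2)$. If $Q\notin X$, then $v(Q)$ is a nonzero null vector and $\rho(v(Q))Q=0$.

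For $Q\in X$ put
\[K_V=K\cap V,\qquad K_U=K\cap U,\qquad d=\dim K_V,\qquad e=\dim K_U,\qquad t=5-d-e.\]
The projection of $K$ to $V$ has kernel $K_U$ and image $K_V^\perp$. Hence its cokernel is $W\cong K_V^*$, and
\[n=2d+t=5+d-e.\]
The $Q$-twist has $d$ holomorphic and $t$ topological directions.

The next lemma is the linear part of the computation of the twists in \cite{Baulieu,ESW}. We give a proof because we need to keep track of the gradings. It uses the fact that the fields form the minimal resolution of the pure spinor ring, for which see \cite{EHSW}.

\begin{lemma}\label{lem:letters}
Let $Q\in Z$. If $Q\notin X$, then $\cL_Q$ is acyclic. If $Q\in X$, then, equivariantly for the stabilizer of $Q$,
\[H^\bullet(\cL_Q)\cong c\cdot\Sym\big(W(2)\big)\otimes\Lambda\big(K_U(2)\big),\]
where $c$, $W(2)$ and $K_U(2)$ have degrees $1$, $2$ and $1$. Moreover $\det K\cong\cO(-2)$ on $X$.
\end{lemma}

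\begin{proof}
Start in dimension ten, and expand the linear part of $\delta$ by the number of derivatives as $\delta^{(0)}+\sum_M\partial_Mh^M+\cdots$. By \eqref{eq:square}, $\delta^{(0)}$ makes $\cL_0$ into a complex
\[\cO\to V_{10}(2)\to\Sigma^*(3)\to\Sigma(5)\to V_{10}(6)\to\cO(8)\]
in degrees $1,\dots,6$, and $[\delta^{(0)},h^M]=-v^M$. So $\cL_0$ is exact away from $X$. Filtering by the number of derivatives proves the first claim, for every $n$.

The complex $\cL_0$ has length $5$, and $X$ has codimension $5$. By the acyclicity lemma \cite{PS}, $\cL_0$ is a resolution of the cokernel of its last map. By the form of $S_2$ that map is a nonzero multiple of $v$, so the cokernel is $\cO_X(8)$. Hence for $Q\in X$ the fibre of $\cL_0$ has cohomology $\Lambda^{5-r}N^*(8)$ in degree $1+r$. For $r=0$ this is spanned by $c$. Therefore $\det N\cong\cO(8)$, so $\det K\cong\cO(-2)$, and the cohomology in degree $1+r$ is $\Lambda^rN$.

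Any two nullhomotopies of multiplication by $v^M$ on a resolution are homotopic. Comparing with a local Koszul resolution, we see that $h^M$ acts on $\Lambda^\bullet N$ by contraction with $\dd v^M\in N^*(2)$, up to sign. So in the spectral sequence for the number of derivatives, the first differential is the Koszul differential of $K(2)\subset V_{10}(2)$. It follows that in dimension ten $\cL_Q$ is a free resolution of $c\cdot\Sym((V_{10}/K)(2))$.

Dimensional reduction is base change along $\Sym(V_{10})\to\Sym(V_{10}/U)$. So in dimension $n$ the cohomology consists of the Tor groups of $\Sym(V_{10}/K)$ and $\Sym(V_{10}/U)$, and these are as stated.
\end{proof}

\begin{corollary}\label{cor:letters}
Let $Q\in X$. Then $H^\bullet(\cA_Q)$ is a subquotient of a sum of copies of
\[W(2)^{\otimes w}\otimes K_U(2)^{\otimes q},\quad\text{placed in degree } k+2w+q,\]
with $k\geq1$ and $w,q\geq0$. The same holds for $\cA^{\rel}_Q$, with the additional condition $k\le w+q$. If $e=0$ and $d\le1$, then $\cA^{\rel}_Q$ is acyclic.
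\end{corollary}

\begin{proof}
Filter by the polynomial degree $k$ and apply Lemma \ref{lem:letters}. Since $v(Q)=0$ we have $\cL_Q=\cL^{\rel}_Q\oplus\CC c$ as complexes. So in the relative case each of the $k$ factors contributes at least $1$ to $w+q$. This also proves the last claim when $d=0$.

Suppose $e=0$ and $d=1$, and choose a translation $\partial_z\in V$ spanning $W$. Since $\delta c=-\frac12[c,c]$ at $Q$, the operators $\partial_z^ic$ generate a copy of the Chevalley--Eilenberg complex of $\g[z]$. By Lemma \ref{lem:letters} its inclusion is a quasi-isomorphism on linear parts. So $\cA_Q^{\rel}$ computes the reduced relative cohomology $\widetilde H^\bullet(\g[z],\g)$. This is zero, because by \cite{GL} the trivial $\g$-module occurs in $H^\bullet(z\g[z])$ only in degree $0$.
\end{proof}

\subsection{Impure Spinors}

\begin{prop}\label{prop:impure}
Let $n\le7$. The complex $\cF$ is acyclic on $\PP\setminus X$. The group $\HH^i(\PP\setminus X,\cF^{\rel})^\chi$ vanishes unless $0\le\Delta\le8-n$ and $i\equiv n\pmod 2$.
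\end{prop}

\begin{proof}
On impure spinors, $v$ is an equivariant map to the homogeneous space of nonzero null vectors, so it is a submersion onto that space. At a null vector in $U$ the tangent space of the null cone contains $V$. Hence $v_V$ vanishes transversally along $Z'=Z\setminus X$, and \eqref{eq:koszul} applies. The first claim now follows from Lemma \ref{lem:letters}.

On $Z'$ the complex $\cL$ is acyclic and $\cL/\cL^{\rel}=\cO\cdot c$. So $\cL^{\rel}$ is equivalent to the trivial line bundle in degree $2$, spanned by $\iota_vA$. Filtering by polynomial degree, we see that $\HH^\bullet(\PP\setminus X,\cF^{\rel})^\chi$ is a subquotient of the sum of the spaces
\[\Sym^k(\g^*)^\g\otimes H^h(Z',\cO(-2\Delta))^\chi,\quad\text{placed in degree }2k+h-2\Delta.\]

The map $v$ fibres $Z'$ over the quadric of null lines in $U$, on which $G$ acts transitively. Fix a null vector $v_0\in U$ and choose a hyperbolic plane in $U$ containing it, with orthogonal complement $U'\subset U$. The kernel $\Sigma_0$ of $\rho(v_0)$ on $\Sigma$ is a semi-spin representation of $\Spin(V\oplus U')=\Spin(8)$. On it $\Gamma(\lambda,\lambda)$ is $v_0$ times the invariant quadratic form. So the fibre over $\CC v_0$ is the complement $Z'_0$ of a quadric in $\PP(\Sigma_0)$, which is affine.

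The unipotent radical of the stabilizer of $\CC v_0$ is $\mathrm{Hom}(U',\CC v_0)$. It is abelian of dimension $8-n$, and it acts trivially on $\Sigma_0$. Therefore $H^h(Z',\cO(-2\Delta))^\chi$ is the $\chi$-part, for the Levi factor, of
\[\Lambda^h\mathrm{Hom}(U',\CC v_0)^*\otimes\Gamma(Z'_0,\cO(-2\Delta)).\]
The one-parameter subgroup of the hyperbolic plane has weight $1$ on $v_0$ and weight $\frac12$ on $\Sigma_0$. It acts here with weight $\Delta-h$, so $h=\Delta$. A lift of $-1\in\mathrm{SO}(V\oplus U')$ acts on $\Sigma_0$ by a sign, so it acts here by $(-1)^h$. The value of $\chi$ on it is $(-1)^n$. Hence $h\equiv n\pmod 2$, and the total degree $2k-h$ has the parity of $n$.
\end{proof}

\subsection{Pure Spinors}

The quotient $K/(K_V\oplus K_U)$ is the graph of an anti-isometry between the $t$-dimensional spaces $K_V^\perp/K_V$ and $K_U^\perp/K_U$, where the complements are taken in $V$ and $U$. By Witt's theorem the $G$-orbits on $X$ are classified by the \emph{type} $(d,e,t)$. Up to a double cover, the stabilizer has Levi factor $\mathrm{GL}(K_V)\times\mathrm{GL}(K_U)\times\mathrm O(t)$. Its nilradical is $\fu=\fu_V\oplus\fu_U$, where
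\[\fu_V=\Lambda^2K_V\oplus(K_V\otimes\CC^t),\qquad\fu_U=\Lambda^2K_U\oplus(K_U\otimes\CC^t).\]
The tangent space of $X$ is $\Lambda^2K^*$. The tangent space of the orbit consists of the sums of forms pulled back from $K/K_U$ and from $K/K_V$. As a representation of the Levi factor it is $\fu^*\oplus\Lambda^2\CC^t$, and the normal space is
\[\nu=K_V^*\otimes K_U^*.\]
The scalars in $\mathrm{GL}(K_V)$ and $\mathrm{GL}(K_U)$ define two weights, which we call the \emph{$V$-weight} and the \emph{$U$-weight}. A vector is \emph{neutral} if both of its weights are zero. The character $\chi$ is neutral.

\begin{lemma}\label{lem:orbits}
Let $\cE$ be a bounded below $G$-equivariant complex of vector bundles of finite rank on $X$. For $Q\in X$ consider the graded representations
\begin{align*}
\mathrm{Loc}_Q&=H^\bullet(\cE_Q)\otimes\Lambda^\bullet\fu^*\otimes\Sym(\nu)\otimes\det\nu\,[-de],\\
\mathrm{For}_Q&=H^\bullet(\cE_Q)\otimes\Lambda^\bullet\fu^*\otimes\Sym(\nu^*)\,[-t(t-1)/2],
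\end{align*}
with $\fu^*$ in degree $1$ and $\nu$ in degree $0$.
\begin{enumerate}
\item If $\mathrm{Loc}_Q$ has no nonzero neutral vector in degree $i$, then the local cohomology of $\cE$ along the orbit of $Q$ has zero $\chi$-part in degree $i$. If this holds for all $Q$, then $\HH^i(X,\cE)^\chi=0$.
\item If $\mathrm{For}_Q$ has no nonzero neutral vector in degree $i$ for all $Q$, then $\HH^i(X,\cE)^\chi=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The orbit $O$ of $Q$ is smooth of codimension $de$. The local cohomology of the structure sheaf along $O$ lies in degree $de$. It has an exhaustive filtration by pole order, with quotients $\Sym^s\nu\otimes\det\nu$. For an equivariant bundle on $O$, the $G$-invariant cohomology is the cohomology of the stabilizer with coefficients in the fibre. This is the Levi-invariant part of the cohomology of $\fu$, so it is a subquotient of the neutral part of the fibre tensored with $\Lambda^\bullet\fu^*$. This proves the first claim of (1). The second follows by adding the orbits one at a time.

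For (2) we may discard the terms of $\cE$ in degrees greater than $i+1$. This changes neither the hypothesis nor the conclusion. By Serre duality it then suffices to apply (1) to $\cE^\vee\otimes\omega_X$ in degree $10-i$. Dualize the representation $\mathrm{Loc}_Q$ of this complex, using $\omega_X\otimes\det\nu=\det(TO)^*$. The result is
\[H^j(\cE_Q)\otimes\Lambda^{h'}\fu\otimes\det(TO)\otimes\Sym(\nu^*),\qquad i=j+\dim O-h'.\]
Put $h=\dim\fu-h'$. Then $\Lambda^{h'}\fu=\Lambda^h\fu^*\otimes\det\fu$, the line $\det\fu\otimes\det(TO)$ is neutral, and $\dim O-\dim\fu=t(t-1)/2$. So up to a neutral character this is the degree $i$ part of $\mathrm{For}_Q$.
\end{proof}

We now apply this to the cohomology of $\cF$ and $\cF^{\rel}$ with support in $X$. Fix $\Delta$ and an orbit of type $(d,e,t)$. Consider integers $J$, $k\geq1$ and $w,q,a,b,s,\alpha,\beta,h_V,h_U\geq0$ satisfying
\begin{equation}\label{eq:D}
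\Delta+n-4=J+w+a+q+b\tag{D}
\end{equation}
and the following side conditions.
\begin{itemize}
\item The space $\Lambda^{h_V}\fu_V$ has a vector of $V$-weight $\alpha$, and $\Lambda^{h_U}\fu_U$ has a vector of $U$-weight $\beta$. In particular
\[h_V\le\alpha,\qquad h_U\le\beta\le e(e+t-1),\qquad h_U\le\tfrac12e(e-1)+et.\]
If $t=0$, then $\alpha=2h_V$ and $\beta=2h_U$.
\item We have $w=a=s=0$ if $d=0$, and $q=b=s=0$ if $e=0$.
\item In the relative case, $k\le w+q$.
\end{itemize}
Put $\sigma_0=k-q-a-2b-2J-3+h_V+h_U$.

\begin{definition}
Such a collection is a \emph{local solution} of degree $\sigma=\sigma_0+de$ if
\begin{align}
(J-e)d&=w+a+s+\alpha,\tag{L1}\label{eq:L1}\\
(J-d)e+q+b&=s+\beta.\tag{L2}\label{eq:L2}
\end{align}
It is a \emph{formal solution} of degree $\sigma=\sigma_0+t(t-1)/2$ if
\begin{align}
Jd+s&=w+a+\alpha,\tag{F1}\label{eq:F1}\\
Je+q+b+s&=\beta.\tag{F2}\label{eq:F2}
\end{align}
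\end{definition}

\begin{prop}\label{prop:weights}
Suppose that no orbit has a local solution of degree $\sigma$, or that no orbit has a formal solution of degree $\sigma$. Then $\HH^{n+\sigma}_X(\PP,\cF)^\chi=0$. The same holds for $\cF^{\rel}$, where orbits with $e=0$ and $d\le1$ may be ignored. Moreover, a closed union of orbits without any local solutions can be removed from $\PP$ without changing $\HH^\bullet(\PP,\cF)^\chi$.
\end{prop}

\begin{proof}
Cohomology with support in $X$ is the cohomology of $\mathcal H^5_X(\cO)\otimes\cF[-5]$. The first factor is filtered by pole order $i\geq0$, with quotients $\Sym^iN\otimes\det N$. Filter the tensor product by $B=i-j$, where $j$ is the degree in $\xi$. The term $\xi^\mu\partial_\mu$ of the differential lowers $B$. The term $\dd_T$ lowers both $i$ and $j$, because $v_V$ vanishes on $X$. The term $\delta$ preserves $j$ and does not raise $i$. So we have an exhaustive filtration by subcomplexes, which is bounded below. Its quotients are the complexes of vector bundles on $X$
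\[\cE_B=\Big(\bigoplus_{i-j=B}\Lambda^j\big(V^*(-2)\big)\otimes\Sym^iN\otimes\det N\,[j-5]\Big)\otimes\cA|_X(-2\Delta)[2\Delta].\]
The differential is $\delta$ on the second factor. On the first it is contraction with the projection $K\to V$.

We compute the fibre of the first factor at $Q$. The part of $K$ which maps isomorphically to its image in $V$ contributes only the top exterior power of the dual of that image. This cancels the corresponding part of $\det N$. The fibre cohomology is therefore a sum of spaces
\[\Lambda^{d-a}\big(W^*(-2)\big)\otimes\Sym^b\big(K_U(2)\big)\otimes\det\big(K_U(2)\big),\quad\text{in degree }e-d+a.\]
Combine this with Corollary \ref{cor:letters}. The total power of $\cO(2)$ is $w+q+b+e-d+a-\Delta$. Call it $1-J$. Since $n=5+d-e$, this is equation \eqref{eq:D}. The total degree is
\[e-d+a+k+2w+q-2\Delta=n+k-q-a-2b-2J-3.\]
The line $\cO(2)=\det K^*$ has weights $(-d,-e)$, while $W$ has weights $(-1,0)$ and $K_U$ has weights $(0,1)$. So the total weights are
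\[(Jd-w-a,\ Je+q+b).\]

The factor $\Lambda^{h_V}\fu_V^*\otimes\Lambda^{h_U}\fu_U^*$ adds $h_V+h_U$ to the degree and $(-\alpha,-\beta)$ to the weights. The factor $\Sym^s\nu\otimes\det\nu$ adds $-s-de$ to both weights, and the factor $\Sym^s\nu^*$ adds $s$ to both. Thus neutral vectors of degree $n+\sigma$ in $\mathrm{Loc}_Q$ and $\mathrm{For}_Q$ give local and formal solutions of degree $\sigma$. Now apply Lemma \ref{lem:orbits} to each $\cE_B$. In the relative case, if $e=0$ and $d\le1$ the fibre of $\cE_B$ is acyclic by Corollary \ref{cor:letters}. The last claim follows from the first part of Lemma \ref{lem:orbits}(1).
\end{proof}

\section{The Obstruction Groups in Each Dimension}\label{sec:dims}

\setcounter{subsection}{-1}
\subsection{Conventions}

For $n\le4$ we take $\Delta\le0$ and use $\cF$. By Lemma \ref{lem:descent} and Propositions \ref{prop:tate}(1) and \ref{prop:impure},
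\[H^\sigma(\Def_\Delta)\cong\HH_X^{n+\sigma}(\PP,\cF)^\chi.\]
For $5\le n\le7$ we take $\Delta\geq0$ and use $\cF^{\rel}$, so that $k-q\le w$. By Corollary \ref{cor:detect} and Proposition \ref{prop:impure}, the anomaly group vanishes as soon as
\begin{equation}\label{eq:goal}
\HH_X^{n+1}(\PP,\cF^{\rel})^\chi=0.
\end{equation}
Two estimates will be used more than once.

\begin{lemma}\label{lem:estimates}
Let $n\geq5$, and consider the relative case.
\begin{enumerate}
\item If $1\le d\le2$, every local solution has degree $\sigma\le(d-2)e-3+\frac12e(e-1)+et$.
\item If $e\geq1$ and there is a formal solution of any degree, then $\Delta\le(n-4)(e+t-2)+e(e+t-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), equation \eqref{eq:L1} gives $2J\geq2e+w+\alpha$. Hence
\[\sigma\le w-2J-3+\alpha+h_U+de\le(d-2)e-3+h_U.\]
For (2), equations \eqref{eq:D}, \eqref{eq:F1} and \eqref{eq:F2} give
\[\Delta+n-4\le J+Jd+s+q+b=(1+d-e)J+\beta=(n-4)J+\beta.\]
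Finally $Je\le\beta\le e(e+t-1)$ by \eqref{eq:F2}.
\end{proof}

\subsection{Dimensions 1, 2 and 3}\label{sec:low}

Suppose first that $n\le4$ and $d\geq1$. Then $e=d+5-n>0$, and a local solution has $J\geq e$ by \eqref{eq:L1}. This contradicts \eqref{eq:D}, whose left side is at most $0$. So only the open orbit, with $d=0$ and $e=5-n$, can have local solutions. There \eqref{eq:D} and \eqref{eq:L2} give
\[\beta=e(\Delta+1-e)-(e-1)(q+b).\]
The right side is negative if $n\le3$, and also if $n=4$ and $\Delta<0$. In these cases $\Def_\Delta$ is acyclic by Proposition \ref{prop:weights}.

\subsection{Dimension 4}

It remains to treat $\Delta=0$. By Section \ref{sec:low} and Proposition \ref{prop:weights} we may remove the orbits with $d\geq1$ from $\PP$. Let $Z^\circ$ and $X^\circ$ be what is left of $Z$ and $X$. Then $X^\circ$ is the orbit of type $(0,1,4)$, and along it $K\to V$ is surjective. So $v_V$ vanishes transversally along all of $Z^\circ$, and $X^\circ$ is a smooth divisor in $Z^\circ$. By \eqref{eq:koszul} we must compute $\HH^\bullet(Z^\circ,\cA)^\chi$.

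By Lemma \ref{lem:letters}, $\cL|_{Z^\circ}$ is acyclic away from $X^\circ$. Near a point of $X^\circ$ it is homotopy equivalent to a complex of two line bundles
\[\cO\cdot c\xrightarrow{\ f\ }\cO\cdot\phi\]
in degrees $1$ and $2$, where $\phi$ spans $K_U(2)$ along $X^\circ$. The function $f$ is a local equation for $X^\circ$, because the linear part of $\delta c$ is $\iota_vA$.

Filter $\cA$ by the polynomial degree $k$. Locally the $k$-th quotient is equivalent to the complex with terms
\[\big(\Lambda^{k-q}\g^*\otimes\Sym^q\g^*\big)^\g\otimes\cO\quad\text{in degree }k+q,\]
whose differential is $f$ times the exact Koszul differential $\kappa$. Its cohomology sheaf in degree $k+q$ is therefore a vector bundle on $X^\circ$, with fibre
\[\kappa\Big(\big(\Lambda^{k-q+1}\g^*\otimes\Sym^{q-1}\g^*\big)^\g\Big)\otimes K_U(2)^{\otimes q},\qquad1\le q\le k.\]
This fibre has $U$-weight zero, while $\fu=\fu_U$ has positive $U$-weights. So the bundle has no $\chi$-part in its higher cohomology. The group $\mathrm O(4)$ in the stabilizer acts on $K_U(2)$ by the determinant, which is the restriction of $\chi$. So the bundle has $\chi$-isotypic sections only if $q$ is odd.

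In degree $k+q=5$ this leaves $(k,q)=(4,1)$, and $(\Lambda^4\g^*)^\g=0$ because $\g$ is semisimple. Hence $H^1(\Def_0)=0$.

\subsection{Dimension 5}

The orbits have types $(0,0,5)$, $(1,1,3)$ and $(2,2,1)$. The first may be ignored. By Lemma \ref{lem:estimates}(1), local solutions on the other two have degree at most $-1$ and $0$ respectively. So \eqref{eq:goal} holds for all $\Delta$.

By Lemma \ref{lem:estimates}(2), both of these orbits have formal solutions only for $\Delta\le5$. So $\HH_X^\bullet(\PP,\cF^{\rel})^\chi=0$ in all degrees when $\Delta>5$.

\subsection{Dimension 6}

The orbits have types $(1,0,4)$, $(2,1,2)$ and $(3,2,0)$. The first may be ignored. By Lemma \ref{lem:estimates}(2), the other two have formal solutions only for $\Delta\le4$ and $\Delta\le2$ respectively. So $\HH_X^\bullet(\PP,\cF^{\rel})^\chi=0$ in all degrees when $\Delta>4$.

For $\Delta\le4$ we use local solutions. On the orbit $(2,1,2)$ they have degree at most $-1$ by Lemma \ref{lem:estimates}(1). On the orbit $(3,2,0)$ we have $\alpha=2h_V$, $\beta=2h_U$ and $h_U\le1$. Consider a local solution there with $\sigma\geq1$. The formula for $\sigma$ and equation \eqref{eq:L1} give
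\[w+h_V\geq2J-2-h_U,\qquad w+2h_V\le3J-6.\]
It follows that $J\geq4-h_U$ and that $w\geq J+2-2h_U\geq J$. If $h_U=0$, then $J\geq4$. If $h_U=1$, then \eqref{eq:L2} gives $2J+q+b\geq8$. In both cases \eqref{eq:D} gives
\[\Delta+2\geq2J+q+b\geq8,\]
which contradicts $\Delta\le4$. So \eqref{eq:goal} holds for all $\Delta$.

\subsection{Dimension 7}

The orbits have types $(2,0,3)$ and $(3,1,1)$, and we use formal solutions. On the first orbit $q=b=s=h_U=0$, and \eqref{eq:F1} reads $2J=w+a+\alpha$. Therefore
\[\sigma=k-a-2J+h_V=(k-w)-2a+(h_V-\alpha)\le0.\]
On the second orbit \eqref{eq:F1} gives $w+\alpha\le3J+s$, and \eqref{eq:F2} gives $J+s\le\beta\le1$. Therefore
\[\sigma\le w+\alpha+\beta-2J-3\le J+s+\beta-3\le-1.\]
So \eqref{eq:goal} holds for all $\Delta$.

\begin{remark}
This is where the argument stops. In dimension $8$ the open orbit has type $(3,0,2)$. The same computation gives only $\sigma\le J-2$, and $J$ grows with the loop order.
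\end{remark}

\subsection{The Quantum Theory}

\begin{theorem}\label{thm:vanishing}
We have $H^1(\Def_\Delta)=0$ for $n\le4$ and $\Delta\le0$, and for $5\le n\le7$ and $\Delta\geq0$. If $n=5$ or $6$ and $\Delta>10-n$, every class in $H^0(\Def_\Delta)$ is a D-term.
\end{theorem}

\begin{proof}
The vanishing was proved above in each dimension. Let $n=5$ or $6$ and $\Delta>10-n$. We have shown that $\HH^\bullet_X(\PP,\cF^{\rel})^\chi=0$, and Proposition \ref{prop:impure} gives $\HH^\bullet(\PP\setminus X,\cF^{\rel})^\chi=0$. So $\HH^n(\PP,\cF^{\rel})^\chi=0$, and Corollary \ref{cor:detect} applies.
\end{proof}

\begin{theorem}\label{thm:quantization}
Let $1\le n\le7$ and let $\g$ be semisimple. Every supersymmetric quantization of maximal super Yang--Mills theory on $\RR^n$ modulo $\hbar^\ell$, with $\ell\geq1$, extends to all orders in $\hbar$. In particular, a supersymmetric quantization exists.
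\end{theorem}

\begin{proof}
The number $(n-4)(\ell-1)$ lies in the range covered by Theorem \ref{thm:vanishing} for every $\ell\geq1$. Apply Proposition \ref{prop:obstruction} inductively. The case $\ell=1$ starts from the classical theory of Theorem \ref{thm:classical}.
\end{proof}

\begin{corollary}\label{cor:fact}
For $n\le7$, the quantum observables of maximal super Yang--Mills theory on $\RR^n$ form a factorization algebra over the completion of $C^\bullet(T)[[\hbar]]$. In other words, they carry an $L_\infty$ action of the supertranslation algebra. For every square-zero supercharge $Q$, its $Q$-twist is a quantization of the $Q$-twisted classical observables.
\end{corollary}

\begin{proof}
By \cite[Volume 2, Chapter 8]{CG}, a solution of the quantum master equation over a dg base ring has a factorization algebra of observables over that ring, which reduces to the classical observables modulo $\hbar$. To pass to the parametrices used there we cut off the propagator near the diagonal. This changes it by a smooth kernel and requires no new counterterms.

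If $[Q,Q]=0$, then $\lambda=uQ$ and $\xi=0$ define a map of dg rings from the completion of $C^\bullet(T)$ to $\CC[[u]]$. Base change along this map is the twist by $Q$, with formal twisting parameter $u$, and it commutes with reduction modulo $\hbar$.
\end{proof}

\end{document}
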